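\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\im}{Im}

\newtheorem{Prop}{Proposition}
\newtheorem{Theo}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Remark}{Remark}
\newtheorem{Cor}{Corollary}

\begin{document}

\title{Dynamical delocalization of the continuum Anderson model\\ by periodic driving}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson model on the real line, where each scatterer oscillates periodically in time with an independent random phase.
Without driving, this model is localized at all energies, and its lattice counterpart at strong disorder stays localized under a fast enough driving.
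We show that on the line the driving delocalizes the dynamics, whatever its frequency and its non-zero amplitude.
Almost surely, on every large dyadic scale, the Floquet resolvent has matrix elements that are only polynomially small in the distance.
A Gaussian wave packet reaches a distance $T^{6/5-\epsilon}$, and a kinetic energy of order $T^{2/5}$, in time $T$ with probability at least $cT^{-4/5}$.
We also prove that the exponents $6/5$ and $2/5$, which are those predicted by the theory of stochastic acceleration, cannot be improved.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the stability of Anderson localization under periodic driving, for a particle whose kinetic energy is unbounded.
Let $H_0=-\partial_x^2+V_0$ be the Anderson Hamiltonian on $\R$.
It is localized at every energy and every disorder strength \cite{DSS,HSS}.
We perturb it into
\begin{equation}\label{general}
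H(t)=H_0+gH_1(t),
\end{equation}
where $H_1(t)$ is a smooth bounded potential, present everywhere in space and periodic in time with frequency $\nu$.
Our question is the following: does localization persist for some values of $g\neq0$ and $\nu$, for instance when $g$ is small and $\nu$ is large?
We take for $H_1$ an array of scatterers oscillating with random phases, and we show that the answer is negative.
Theorem \ref{Tresolvent} rules out the decay of the resolvent on which proofs of localization rest, and Theorem \ref{Ttransport} shows that the motion is faster than ballistic with polynomially small probability.

\paragraph{Localization and periodic driving.}
The rigorous results that we know for driven Anderson models go in the opposite direction, and they concern the lattice.
Soffer and Wang \cite{SW} and Bourgain and Wang \cite{BW} showed that localization at strong disorder is stable under periodic and quasi-periodic perturbations that decay in space.
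Ducatez and Huveneers \cite{DH} removed the decay assumption in the periodic case, for frequencies above an explicit threshold.
They lift the problem to a time-independent operator on the product of space with a frequency axis.
The disorder is constant along this axis, so they take whole columns of the product as the independent units, and they use the invariance of the problem under frequency shifts to control each column.

On the lattice, the bounded band width confines the resonances to a finite part of each column.
On the line, waves propagate at all heights of the column above some level, and the localization length of $H_0$ diverges with the height.
This alone does not decide the issue.
A periodic driving brings no fresh randomness as time passes, and interference is well known to stop the absorption of energy in other Floquet systems, such as the kicked rotor \cite{FGP}.
As in the work of Germinet, Klein and Schenker on Landau Hamiltonians \cite{GKS}, we establish delocalization through lower bounds on transport.
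We do not determine the spectral type.

\paragraph{Stochastic acceleration.}
Our exponents can be guessed from a classical picture, which plays no role in the proofs.
A particle of large energy $E$ crosses a scatterer in a time of order $E^{-1/2}$, so its energy changes by a random amount of order $E^{-1/2}$.
If the changes are independent, the energy performs a random walk whose generator, in units of one scatterer, is
\begin{equation}\label{generator}
\mathcal L F=\kappa\Big(\frac{F''}{E}-\frac{F'}{E^2}\Big)
\end{equation}
for some $\kappa>0$.
Reaching the energy $N$ then takes a length $N^3$ and a time $T=N^{5/2}$.
This suggests
\begin{equation}\label{prediction}
E\sim T^{2/5},\qquad |x|\sim T^{6/5}.
\end{equation}
These laws were proposed in \cite{GFZ,Ros}.
Aguer, De Bi\`evre, Lafitte and Parris \cite{ADLP} obtained them, numerically and from a random walk approximation, for classical particles among periodic scatterers with random phases.
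Our model is a quantum version of theirs.

The obstacle to a proof is that the walk \eqref{generator} is recurrent.
The particle keeps returning to low energies, where it is reflected and meets again the scatterers that it has already seen.
In the quantum problem, this is where Anderson localization acts.
The rigorous works known to us avoid this situation.
For classical particles, they treat the weak coupling limit in dimension $d\ge3$ \cite{KP}, non-gradient forces in $d\geq4$ \cite{DK}, or a Markov approximation without recollisions in $d>5$ \cite{SDB}.
For quantum particles, they use potentials that are random in time \cite{EKS,HKOS,HSoSt}.
On a torus, a smooth bounded potential cannot produce power-law growth of the energy at all \cite{Bou}.

Since $\mathcal LE^2=0$, a single excursion of the walk reaches the energy $N$ with a probability of order $N^{-2}=T^{-4/5}$.
This is the lower bound that we obtain for the true dynamics.

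\paragraph{Columns and absorbed solutions.}
We start from the idea of \cite{DH}: we pass to the space-frequency picture, and we treat the infinite columns as independent units.
Here a column acts as a transfer matrix on infinitely many channels, and its second moments are governed by \eqref{generator} at high energy.
We never analyze the dynamics at low energy.
Instead we send in a fast wave and propagate it column by column, deleting whatever falls below a fixed energy.
The resulting function depends only on the columns already crossed, so it can be estimated with Lyapunov functions, as for the random walks of Lamperti \cite{Lam}.
It solves the true equation up to a source at low energy, and this source absorbs almost all of the incoming flux.
The true resolvent cannot absorb anything.
Comparing the two, in the spirit of the duality between control and observation \cite{Lions}, we find that the true wave must also reach low energies.
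Reciprocity turns this into the acceleration of slow particles.

\paragraph{Organisation of the paper.}
Section \ref{Smodel} contains the model and the results.
In Section \ref{Sproof} we deduce the two theorems from two propositions on the resolvent.
Section \ref{Scolumn} analyzes a single column, and the two propositions are proved in Section \ref{Ssolutions}.
Section \ref{Scor} deals with the corollary.

\section{Model and results}\label{Smodel}

\subsection{The model}

We write $p=-i\partial_x$ and consider on $L^2(\R)$ the Hamiltonian
\begin{equation}\label{model}
H(t)=p^2+V_0(x)+W(x)\e^{-i\nu t}+\overline{W(x)}\e^{i\nu t},
\end{equation}
with propagator $U(t,s)$. We make two assumptions.

\bigskip
\textbf{(S) Static potential.}
We have $V_0(x)=\sum_{j\in\Z}v_jw_0(x-j)$, where $w_0\in C_c^\infty(0,1)$ is real and $(v_j)$ is a stationary real sequence with $|v_j|\le M$.

\bigskip
\textbf{(D) Driving.}
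We have $W(x)=g\sum_{j\in\Z}\e^{i\phi_j}w_1(x-j)$, where $w_1\in C_c^\infty(0,1)$ is real and $\int w_1\ne0$.
The phases $\phi_j$ are i.i.d., uniform on $[0,2\pi]$, and independent of $(v_j)$.
The real numbers $g\neq0$ and $\nu>0$ are arbitrary.

\bigskip
The $j$-th scatterer is thus modulated by $2g\,w_1(x-j)\cos(\nu t-\phi_j)$.
Constants $c,C$ may depend on $w_0,w_1,M,g,\nu$ and on the fixed parameters of each statement.
We write $\EE$ for the full expectation, $\EE_\phi$ for the expectation over the phases, and $\chi_j$ for the indicator of $[j-\frac12,j+\frac12]$.
Scalar products are antilinear in the first argument.

\begin{Remark}\label{Rstatic}
Assumption (S) covers the Anderson model, where $w_0\geq0$ is not zero and the $v_j$ are i.i.d.\ with a bounded density.
In that case, by \cite[Theorem 1.2]{HSS}, for every $E_1$ there are $C,\mu>0$ such that
\begin{equation}\label{HSSbound}
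\EE\sup_{|h|\le1}\big\|\chi_i\,h(H_0)\one(H_0\le E_1)\,\chi_j\big\|\le C\e^{-\mu|i-j|},\qquad H_0=p^2+V_0 .
\end{equation}
\end{Remark}

Our initial states are the Gaussians
$$\gamma_y(x)=(\pi\sigma^2)^{-1/4}\e^{-(x-y)^2/2\sigma^2},$$
of arbitrary width $\sigma>0$, with a center $y$ chosen uniformly in a unit cell.
For an operator $B\ge0$ we set
$$
\av{B}_T=\frac2T\int_0^\infty dt\,\e^{-2t/T}\int_0^1dy\;\EE\big\|B^{1/2}U(t,0)\gamma_y\big\|^2 .
$$

\subsection{The Floquet operator}

We label the frequency axis by the energy that is available to the particle.

\begin{Def}
For $\lambda\in\R$, let $\mathcal H_\lambda=\bigoplus_{E\in\lambda+\nu\Z}L^2(\R)$.
We call $E$ a channel, and we write the elements of $\mathcal H_\lambda$ as $\hat\psi=(\psi_E)$. We define
$$
(\hat H\hat\psi)_E=(p^2-E)\psi_E+(\hat V\hat\psi)_E,\qquad
(\hat V\hat\psi)_E=V_0\psi_E+W\psi_{E-\nu}+\overline W\psi_{E+\nu}.
$$
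For $\eta>0$ we set $G=(\hat H-i\eta)^{-1}$, and we denote its blocks by $G_{E,E'}$.
\end{Def}

The operator $\hat H$ is self-adjoint, since $\hat V$ is bounded and symmetric.

\begin{Remark}
The operator $\hat H$ depends on $\lambda$ only through the set $\lambda+\nu\Z$.
This is the shift symmetry used in \cite{DH}.
It makes $G_{E,E'}$ well defined for all real $E,E'$ with $E-E'\in\nu\Z$.
\end{Remark}

\begin{Prop}\label{Pplancherel}
Let $\eta=1/T$, and let $\Pi$ be a deterministic orthogonal projection on $L^2(\R)$. Then
\begin{equation}\label{plancherel}
\int_0^1dy\int_\R dE'\sum_{E\in E'+\nu\Z}\EE\|\Pi\, G_{E,E'}\gamma_y\|^2=\pi T\av{\Pi}_T .
\end{equation}
One may equally integrate over $E$ and sum over $E'$.
\end{Prop}

\begin{proof}
Identify $\hat\psi$ with the periodic function $F(t)=\sum_E\psi_E\e^{-i(E-\lambda)t}$.
Then $\hat H+\lambda$ becomes $H(t)-i\partial_t$, whose unitary group at time $\tau$ maps $F$ to $U(t,t-\tau)F(t-\tau)$, see \cite{How}.
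Taking $\lambda=E'$ and $F=\gamma_y$, we get
$$
\sum_E\|\Pi G_{E,E'}\gamma_y\|^2=\frac\nu{2\pi}\int_0^{2\pi/\nu}\Big\|\int_0^\infty\e^{i(E'+i\eta)\tau}\,\Pi\, U(t,t-\tau)\gamma_y\,d\tau\Big\|^2dt .
$$
We integrate over $E'$ with Plancherel's theorem.
A time shift adds a constant to all the phases, so $U(t,t-\tau)$ has the law of $U(\tau,0)$. This gives \eqref{plancherel}.
\end{proof}

\begin{Prop}[Reciprocity]\label{Preciprocity}
Let $\mathcal C$ be the complex conjugation in each channel. Then $G(\phi)^*=\mathcal C\,G(-\phi)\,\mathcal C$.
For deterministic $f\in L^2(\R)$ and $n\in\Z\cup\{-\infty\}$,
\begin{equation}\label{reciprocity}
\int_n^\infty\EE|\langle\gamma_y,G_{E',E}f\rangle|^2dy
=\sum_{j\ge n}\int_0^1\EE\Big|\int f(x+j)\,(G_{E,E'}\gamma_y)(x)\,dx\Big|^2dy .
\end{equation}
\end{Prop}

\begin{proof}
The first claim follows from $\mathcal C\hat H(\phi)\mathcal C=\hat H(-\phi)$.
It gives $\langle\gamma_y,G_{E',E}(\phi)f\rangle=\int f\,G_{E,E'}(-\phi)\gamma_y$.
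The law of the model is invariant under $\phi\to-\phi$ and under integer translations, and \eqref{reciprocity} follows.
\end{proof}

\subsection{Results}

Given $E_*$, let $P_*$ be the projection on the channels in $[0,E_*]$.
Our first theorem says that some low-energy source at a large distance always produces a sizeable field at the origin.
It holds for each realization of the static potential.

\begin{Theo}\label{Tresolvent}
For $0<\epsilon<1/4$, there exists $E_*$ with the following property.
Fix any $\lambda\in\R$ and any sequence with $|v_j|\le M$.
Then for almost all phases, and for all large enough $L\in\{2^n\}$, there is an integer $j\in[L^{1-\epsilon},2L]$ such that
$$
\big\|\chi_0\,(\hat H-iL^{-5/6})^{-1}\chi_jP_*\big\|\ge L^{-2/3}.
$$
\end{Theo}

\begin{Remark}
For $g=0$ and the Anderson model, this norm is almost surely smaller than any power of $L$, uniformly in such $j$.
Indeed the channels decouple, and one can split $(H_0-E-i\eta)^{-1}$ with a smooth energy cutoff above $E_*+1$.
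The low part is controlled by \eqref{HSSbound}.
The high part is a smooth function of $H_0$, whose kernel decays faster than any power \cite{GK}.
\end{Remark}

Our second theorem describes the evolution of a wave packet.

\begin{Theo}\label{Ttransport}
Assume (S) and (D). For all $\sigma,\epsilon,A>0$, there are $c,C>0$ such that, for $T$ large enough,
\begin{enumerate}
\item (Lower bounds)
\begin{equation}\label{lower}
\av{\one(|x|\ge T^{6/5-\epsilon})}_T\ge cT^{-4/5},\qquad
\av{\one(p^2\ge cT^{2/5})}_T\ge cT^{-4/5}.
\end{equation}
\item (Upper bound)
\begin{equation}\label{upper}
\av{\one(p^2\ge T^{2/5+\epsilon})}_T\le CT^{-A}.
\end{equation}
\end{enumerate}
\end{Theo}

\begin{Cor}\label{Cmoments}
For all $q,\epsilon>0$ and $T$ large enough,
$$
T^{\frac{6q-4}5-\epsilon}\le\av{|x|^q}_T\le T^{\frac{6q}5+\epsilon},\qquad\quad
cT^{\frac{q-4}5}\le\av{|p|^q}_T\le T^{\frac q5+\epsilon}.
$$
\end{Cor}

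In particular the mean square displacement is at least $T^{8/5-\epsilon}$.
For $q>4$, the moments of the position grow faster than ballistically and those of the momentum are unbounded, which cannot happen without driving.
As $q\to\infty$, the growth exponents divided by $q$ converge to the values predicted by \eqref{prediction}.

\begin{Remark}
We expect the probabilities in \eqref{lower} to be of order one, and the Floquet spectrum to be continuous.
Neither is proved here.
In particular, for fixed $q$ our two bounds differ by a factor $T^{4/5+\epsilon}$, and we do not show that $\av{p^2}_T$ diverges.
\end{Remark}

\section{Proof of Theorems \ref{Tresolvent} and \ref{Ttransport}}\label{Sproof}

By reciprocity, we may follow a fast wave down to low energies, instead of a slow wave up to high energies.
Let us define the source of this fast wave.
Choose $\delta_0\in(0,\frac14)$ such that $w_0$ and $w_1$ are supported in $[\delta_0,1-\delta_0]$.
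The potential then vanishes in the \emph{gaps} $(j-\delta_0,j+\delta_0)$.
Let $\vartheta$ be a smooth real function, equal to $0$ for $x\le-\delta_0/2$ and to $1$ for $x\ge\delta_0/2$.
For $E\ge1$, $\eta\in[0,1]$ and $k=\sqrt{E+i\eta}$, we put
\begin{equation}\label{source}
f_{E,\eta}=(p^2-k^2)\big(\vartheta\,k^{-1/2}\e^{ikx}\big)=-k^{-1/2}(2ik\vartheta'+\vartheta'')\e^{ikx}.
\end{equation}
This function is supported in the gap at $0$, and $\|f_{E,\eta}\|\le CE^{1/4}$.
We write $\hat f_{E,\eta}\in\mathcal H_E$ for the same function placed in the channel $E$.

The first proposition says that a wave of energy $E_0$ reaches the low channels within a time of order $E_0^{5/2}$, far from its source.
The second one says that it does not arrive there much earlier.
Both hold uniformly in the sequence $(v_j)$.

\begin{Prop}[Descent]\label{Pdescent}
For $0<\epsilon<1/4$, there exist $E_*$ and $C$ such that the following holds.
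Let $E_0$ be large, $E_0\le R\le E_0^2$ and $\eta=R^{-5/2}$.
There are a random vector $\hat\rho=P_*\hat\rho\in\mathcal H_{E_0}$, supported in $2E_0^{3-\epsilon}\le x\le2R^3$, and a random variable $\Xi\geq0$ such that
$$
|\langle\hat\rho,G\hat f_{E_0,0}\rangle|\ge1-\Xi,\qquad \EE_\phi\|\hat\rho\|^2\le C,\qquad\EE_\phi\,\Xi\le CE_0/R .
$$
\end{Prop}

\begin{Prop}[No early descent]\label{Pearly}
Let $\epsilon,A>0$. For $\eta>0$ small enough, $E_0\ge\eta^{-2/5-\epsilon}$, and any channel $E'\le\eta^{-2/5}$ in $E_0+\nu\Z$,
$$
\EE_\phi\|G_{E',E_0}f_{E_0,\eta}\|^2\le CE_0^{-A}.
$$
\end{Prop}

They are proved in Section \ref{Ssolutions}.

\subsection{The resolvent}

\begin{proof}[Proof of Theorem \ref{Tresolvent}]
We apply Proposition \ref{Pdescent} with $R=L^{1/3}$, and with $E_0$ a point of $\lambda+\nu\Z$ closest to $R^{1-\epsilon/2}$.
Then $\eta=L^{-5/6}$, and $E_0^{3-\epsilon}\ge L^{1-\epsilon}$ for large $L$.
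By Markov's inequality, the events $\Xi>1/2$ and $\|\hat\rho\|>L^{1/24}$ have probabilities that are summable over $L=2^n$.
So almost surely neither occurs for large $L$.
There is then an integer $j\in[L^{1-\epsilon},2L]$ with
$$\|\chi_jP_*G\hat f_{E_0,0}\|\ge cL^{-1/24}L^{-1/2}.$$
Since $\|\hat f_{E_0,0}\|\le CL^{1/12}$, we get $\|\chi_jP_*G\chi_0\|\ge cL^{-5/8}\ge L^{-2/3}$.
By Proposition \ref{Preciprocity}, this norm equals $\|\chi_0G(-\phi)\chi_jP_*\|$, and $-\phi$ has the law of $\phi$.
\end{proof}

\subsection{The lower bounds}

We first check that a wave in the low channels has a sizeable overlap with Gaussians.

\begin{Prop}\label{Pgauss}
Let $\ell\ge1$ and $\hat\psi=G\hat f$, with $\hat f$ supported in $x\le1$.
There is a constant $C$, depending on $E_*$ and $\sigma$ but not on $\eta$, such that
$$
\|\one(x\ge2\ell)P_*\hat\psi\|^2\le C\sum_E\int_\ell^\infty|\langle\gamma_y,\psi_E\rangle|^2dy+C\ell^{-2}\|\hat\psi\|^2 .
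$$
\end{Prop}

\begin{proof}
Let $\zeta$ be smooth, with $\one(x\geq2\ell)\le\zeta\le\one(x\geq\ell)$ and $|\zeta'|+|\zeta''|\le C/\ell$. Put $\hat u=\zeta\hat\psi$. Then
$$
(p^2-E-i\eta)u_E=-(\hat V\hat u)_E-2(\zeta'\psi_E)'+\zeta''\psi_E .
$$
Let $D\ge1$ and $\Pi_E=\one(p^2\le2|E|+D)$.
On the range of $1-\Pi_E$ we have $|p^2-E-i\eta|\ge(p^2+D)/2$, so that
$$
\|(1-\Pi_E)u_E\|\le\frac2D\|(\hat V\hat u)_E\|+\frac C\ell\|\psi_E\| .
$$
The operator $(\Gamma u)(y)=\langle\gamma_y,u\rangle$ is a constant multiple of $\e^{-\sigma^2p^2/2}$.
With the weight $\omega_E=\e^{-\sigma^2|E|}$, we therefore have $\omega_E\|\Pi_Eu_E\|\le C_D\|\Gamma u_E\|$.
Moreover $\|\omega\hat V\hat u\|\le C_1\|\omega\hat u\|$, with $C_1$ independent of $D$.
Taking $D=\max(1,4C_1)$ and summing the squares over $E$, we obtain
$$\|\omega\hat u\|\le C\|\Gamma\hat u\|+C\ell^{-1}\|\hat\psi\|.$$
To conclude, note that $\omega_E\ge c$ on $[0,E_*]$, and that $\|[\Gamma,\zeta]\|\le C/\ell$ by Schur's test.
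\end{proof}

\begin{proof}[Proof of \eqref{lower}]
We may assume $\epsilon<1/4$.
Let $\eta=1/T$, $R=T^{2/5}$, $N=\delta R$ and $\ell=N^{3-\epsilon}$.
We fix $\delta\le1/2$ so small that $\EE_\phi\Xi\le1/2$ in Proposition \ref{Pdescent} for all $E_0=E\in[N,2N]$.
For such $E$, the Cauchy--Schwarz inequality gives
$$\EE\|\one(x\ge2\ell)P_*G\hat f_{E,0}\|^2\ge c.$$
We have $\ell^{-1}\|G\hat f_{E,0}\|\le C\ell^{-1}TN^{1/4}\le CN^{\epsilon-1/4}$, which tends to $0$.
Propositions \ref{Pgauss} and \ref{Preciprocity} then yield, for large $T$,
\begin{equation}\label{basic}
\sum_{E'}\int_0^1dy\;\EE\sum_{j\ge\lfloor\ell\rfloor}\Big|\int f_{E,0}(x+j)(G_{E,E'}\gamma_y)(x)\,dx\Big|^2\ge c .
\end{equation}
The functions $f_{E,0}(\cdot+j)$ in this sum have disjoint supports contained in $x\le-\ell/2$.
Hence, for any $u\in L^2(\R)$,
\begin{equation}\label{bessel}
\sum_{j\ge\lfloor\ell\rfloor}\Big|\int f_{E,0}(x+j)u(x)dx\Big|^2\le C\sqrt N\,\|\one(|x|\ge\ell/2)u\|^2 .
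\end{equation}
We insert this in \eqref{basic}, integrate over $E\in[N,2N]$ and use \eqref{plancherel}. This gives
$$cN\le C\sqrt N\,T\av{\one(|x|\ge\ell/2)}_T.$$
Since $\sqrt N/T=\sqrt\delta\,T^{-4/5}$ and $\ell/2\ge T^{6/5-\epsilon}$, the first bound in \eqref{lower} follows.

For the second bound, split $u=u_1+u_2$ with $u_1=\one(p^2<N/4)u$.
By \eqref{source}, the Fourier transform of $f_{E,0}$ is $O(N^{-n})$ on $|p|\le\sqrt N/2$, for every $n$.
The integrals $\int f_{E,0}(x+j)u_1(x)dx$ are the Fourier coefficients of the $2\pi$-periodization of a product of two Fourier transforms, and this periodization has at most $C\sqrt N$ non-zero terms.
So $u_1$ contributes at most $C_nN^{-n}\|u\|^2$ to the left side of \eqref{bessel}, while $u_2$ contributes at most $C\sqrt N\|u_2\|^2$.
Arguing as before,
$$cN\le C\sqrt N\,T\av{\one(p^2\ge N/4)}_T+C_nN^{-n}T,$$
and the last term is negligible.
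\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of \eqref{upper}]
Since $\epsilon$ is arbitrary, we may prove the bound for $\Pi=\one(p^2\ge T^{2/5+2\epsilon})$.
Let $\eta=1/T$, let $\hat\gamma$ be $\gamma_y$ placed in the channel $E'$, and let $\hat\psi=G\hat\gamma$.
By \eqref{plancherel}, we must show that $\int_0^1dy\int dE'\,\EE\|\Pi\hat\psi\|^2$ is smaller than any power of $\eta$.
Put $N=2T^{2/5+\epsilon}$. We distinguish three contributions.

\emph{1. Sources with $|E'|>T^{2/5}$.}
Write $\hat H-i\eta=B-E'$.
The vectors $B^m\hat\gamma$ are bounded in every Sobolev norm, uniformly in $E'$, and
$$
\hat\psi=-\sum_{m<n}(E')^{-m-1}B^m\hat\gamma+(E')^{-n}GB^n\hat\gamma .
$$
Therefore $\|\Pi\hat\psi\|\le C_n(T^{-n/5}|E'|^{-1}+T|E'|^{-n})$ for every $n$.
The integral of the square over $|E'|>T^{2/5}$ is negligible.

\emph{2. Sources with $|E'|\le T^{2/5}$, channels $E\le N$.}
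The equation for $\hat\psi$ reads
$$(p^2+1+N-E)\psi_E=(N+1+i\eta)\psi_E-(\hat V\hat\psi)_E+\delta_{E,E'}\gamma_y .$$
Let $\|\hat\psi\|_{n,N}^2=\sum_{E\le N}\|(1+p^2)^n\psi_E\|^2$.
Since $V_0$ and $W$ have bounded derivatives, we get $\|\hat\psi\|_{n+1,N}\le C_nN\|\hat\psi\|_{n,N+\nu}+C_n$.
Iterating from $\|\hat\psi\|\le T$ gives $\|\hat\psi\|_{n,N}\le C_nN^nT$.
Hence $\sum_{E\le N}\|\Pi\psi_E\|^2\le C_nT^{2-2n\epsilon}$.

\emph{3. Sources with $|E'|\le T^{2/5}$, channels $E>N$.}
Let $E\ge N/2$ and $k=\sqrt{E+i\eta}$.
In the gap at $j$ we have
$$\psi_E=k^{-1/2}\big(a_j\e^{ik(x-j)}+b_j\e^{-ik(x-j)}\big)$$
for some numbers $a_j,b_j$.
Integration by parts gives $\int f_{E,\eta}(x-j)\psi_E(x)dx=-2ib_j$.
By \eqref{reciprocity} with $n=-\infty$ and Proposition \ref{Pearly}, for every $A$,
$$
\int_0^1dy\,\EE\sum_j|b_j|^2\le C\,\EE\|\Gamma G_{E',E}f_{E,\eta}\|^2\le C_AE^{-A}.
$$
The reflection $x\to-x$ preserves (S) and (D) and exchanges $a$ and $b$, so the same bound holds for the $a_j$.
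Variation of constants on $[j,j+1]$ gives
$$
\|\psi_E\|^2_{L^2(j,j+1)}\le C(|a_j|^2+|b_j|^2)+\frac CE\sum_{|l|\le1}\|\psi_{E+l\nu}\|^2_{L^2(j,j+1)} .
$$
Thus $X_E=\int_0^1\EE\|\psi_E\|^2dy$ satisfies $X_E\le C_AE^{-A}+CE^{-1}\sum_{|l|\le1}X_{E+l\nu}$ for $E\geq N/2$.
We iterate this $n$ times, starting from $E>N$, and we use the trivial bound $X\le T^2\le E^5$ at the last step.
We obtain $X_E\le CE^{-A}+CE^{5-n}$, whose sum over $E>N$ is negligible.
\end{proof}

\section{Transfer through one column}\label{Scolumn}

Fix $\lambda\in\R$, $\eta\in[0,1]$ and $E_*\ge10(1+\nu)$. We keep only the channels in
$$\mathcal E=(\lambda+\nu\Z)\cap[E_*/2,\infty).$$
The constants of this section do not depend on $\lambda$, $\eta$, $E_*$ or on the realization.
We will often use that $E/E'\le1+|l|\nu$ when $E,E'\ge1$ differ by at most $|l|\nu$.

Let $k_E=\sqrt{E+i\eta}$, and consider the system
\begin{equation}\label{ODE}
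-y_E''+\sum_{E'\in\mathcal E}\hat V_{EE'}(x)\,y_{E'}=k_E^2\,y_E,\qquad E\in\mathcal E .
\end{equation}
We describe a solution by its right-moving and left-moving amplitudes $\Psi=(a,b)\in\ell^2(\mathcal E;\mathbb C^2)$, defined by
$$y_E=k_E^{-1/2}(a_E+b_E),\qquad y_E'=ik_E^{1/2}(a_E-b_E).$$
We index the two components by $\alpha=\pm$, and we set $J=\mathrm{diag}(1,-1)$.
On the column $0\le x\le1$, write $\Psi(x)=\e^{iJkx}S(x)\Psi(0)$.
Then $S(0)=1$ and $S'=QS$, where $Q$ is the bounded operator
\begin{equation}\label{Q}
Q^{\alpha\beta}_{EE'}(x)=-\frac{i\alpha}2\,k_E^{-1/2}\,\hat V_{EE'}(x)\,k_{E'}^{-1/2}\,\e^{-i(\alpha k_E-\beta k_{E'})x}.
\end{equation}
We abbreviate $S=S(1)$.
The transfer matrix of the column is $\mathcal T_0=\e^{iJk}S$, and $\mathcal T_j$ is defined in the same way for $[j,j+1]$.
It depends only on $(v_j,\phi_j)$, and
\begin{equation}\label{gauge}
(\mathcal T_j)_{E+l\nu,E}=\e^{il\phi_j}\,(\mathcal T_j)_{E+l\nu,E}\big|_{\phi_j=0}.
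\end{equation}

\subsection{Decay along the frequency axis}

\begin{Prop}\label{Pdyson}
For $E,E+l\nu\in\mathcal E$, $x\in[0,1]$ and any $n$,
\begin{align}
|S_{E+l\nu,E}(x)-\delta_{l,0}|&\le C\,2^{-|l|}E^{-\max(|l|,1)/2},\label{D1}\\
|S^{-\alpha,\alpha}_{E+l\nu,E}|&\le C_n2^{-|l|}E^{-n},\label{D2}\\
|\partial_\eta S_{E+l\nu,E}|&\le C\,2^{-|l|}E^{-1}.\label{D3}
\end{align}
\end{Prop}

\begin{proof}
The term of order $m\geq1$ in the Dyson series of $S(x)$ is a sum of at most $6^m$ integrals
\begin{equation}\label{dyson}
\int_{0<x_1<\dots<x_m<x}\ \prod_{i=1}^mQ^{\alpha_i\alpha_{i-1}}_{E_iE_{i-1}}(x_i)\,dx_1\cdots dx_m ,
\end{equation}
one for each path $(E_i,\alpha_i)$ that starts in the channel $E$ and satisfies $|E_i-E_{i-1}|\le\nu$.
It vanishes for $m<|l|$.
Since $|\im k_E|\le1$, each factor is at most $C(1+m\nu)^{1/2}E^{-1/2}$.
The simplex has volume at most $1/m!$, so the term of order $m$ is bounded by
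\begin{equation}\label{order}
C^mm^{-m/2}E^{-m/2}.
\end{equation}
Summing over $m\ge\max(|l|,1)$ gives \eqref{D1}.
Since $|\partial_\eta k_{E_i}|\le E_i^{-1/2}$, a derivative in $\eta$ costs a factor $Cm(1+m\nu)E^{-1/2}$. This gives \eqref{D3}.

For \eqref{D2}, take $x=1$ and extend the potential of the column by zero.
The integral \eqref{dyson} then runs over $\{x_1<\dots<x_m\}\subset\R^m$, a domain that is invariant under the flow of $\partial=\sum_i\partial_{x_i}$.
The vector field $\partial$ multiplies the product of the exponentials by $-i(\alpha_mk_{E_m}-\alpha_0k_E)$.
When $\alpha_m=-\alpha_0$, this number has modulus at least $\sqrt E$.
We integrate by parts $2n$ times with $\partial$.
There are no boundary terms, and the bound \eqref{order} gets multiplied by $C_nm^{2n}E^{-n}$.
\end{proof}

\subsection{The jump rates}

In this subsection $\eta=0$.
Complex conjugation exchanges the two directions and changes the sign of the phase, so we may set
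$$q_l(E)=|S^{++}_{E+l\nu,E}|^2=|S^{--}_{E+l\nu,E}|^2,$$
with $q_l(E)=0$ if $E+l\nu\notin\mathcal E$.
By \eqref{gauge}, these numbers do not depend on the phase.
The next result is the quantum counterpart of the single-collision computation in \cite{ADLP}.
We put
$$\kappa=\tfrac14\nu^2g^2\Big(\int w_1\Big)^2>0.$$

\begin{Prop}\label{Prates}
For $E\ge E_*$ and any $n$,
$$
\sum_lq_l=1+O(E^{-n}),\qquad
\sum_ll\nu\,q_l=-\frac\kappa{E^2}+O(E^{-5/2}),\qquad
\sum_l(l\nu)^2q_l=\frac{2\kappa}E+O(E^{-3/2}).
$$
\end{Prop}

\begin{proof}
\emph{Conservation of the flux.}
Since $iJQ$ is self-adjoint, we have $S^*JS=J=SJS^*$.
With \eqref{D2}, this shows that $\sum_{E'}|S^{++}_{E'E}|^2$ and $\sum_{E'}|S^{++}_{EE'}|^2$ are both $1+O(E^{-n})$.
This gives the first claim. Consider now the net current
$$
I(E)=\sum_{E_1\le E<E_2}\big(|S^{++}_{E_2E_1}|^2-|S^{++}_{E_1E_2}|^2\big).
$$
The increment $I(E)-I(E-\nu)$ is the difference of the two sums above, and $I(E)\to0$ as $E\to\infty$ by \eqref{D1}.
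Hence $I(E)=O(E^{-n})$ for every $n$.

\emph{Jumps with $|l|\ge2$.}
By \eqref{D1}, $q_l\le C4^{-|l|}E^{-3}$ for $|l|\ge3$.
For $l=\pm2$, we look at the terms of order two in \eqref{dyson}.
The path with $\alpha_1=+$ has modulus $g^2(\int w_1)^2/(8E)+O(E^{-3/2})$.
The path with $\alpha_1=-$ is $O(E^{-3/2})$, by one integration by parts in $x_2$.
So $q_{\pm2}=\kappa_2E^{-2}+O(E^{-5/2})$, with the same constant $\kappa_2$ for both signs.
Inserting these bounds in $I(E)=O(E^{-n})$, we find
\begin{equation}\label{balance}
q_1(E)=q_{-1}(E+\nu)+O(E^{-5/2}).
\end{equation}

\emph{Jumps with $l=-1$.}
Write $S^{++}_{E-\nu,E}=s_1+s_2+s_3+O(E^{-2})$, where $s_m=O(E^{-m/2})$ is the term of order $m$.
Paths with at most three steps do not see the lower end of $\mathcal E$, so \eqref{dyson} defines $s_1,s_2,s_3$ as smooth functions of the real variable $E$.
We have
$$
|s_1|^2=\frac{g^2}{4k_Ek_{E-\nu}}\Big|\int w_1(x)\e^{i(k_E-k_{E-\nu})x}dx\Big|^2 .
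$$
Therefore $|s_1|^2=\kappa/(\nu^2E)+O(E^{-2})$ and $\partial_E|s_1|^2=-\kappa/(\nu E)^2+O(E^{-3})$.
Also $s_1'=O(E^{-3/2})$.

A derivative in $E$ always gains a factor $E^{-1/2}$, so $s_3'=O(E^{-2})$.
We claim that $s_2'=O(E^{-2})$ too.
This is clear when the derivative falls on the prefactors in \eqref{Q}.
When it falls on the exponentials and $\alpha_1=+$, it gains $E^{-3/2}$, because only differences of neighboring $k$'s occur.
When $\alpha_1=-$, it gains $E^{-1/2}$, and an integration by parts in $x_2$ gains another $E^{-1/2}$.
It follows that $\partial_E|s_1+s_2+s_3|^2=\partial_E|s_1|^2+O(E^{-5/2})$.
Since $q_{-1}=|s_1+s_2+s_3|^2+O(E^{-5/2})$, we obtain
$$
q_{-1}(E)=\frac\kappa{\nu^2E}+O(E^{-3/2}),\qquad q_{-1}(E+\nu)-q_{-1}(E)=-\frac\kappa{\nu E^2}+O(E^{-5/2}).
$$
With \eqref{balance} and the bounds for $|l|\ge2$, this gives the last two claims.
\end{proof}

\subsection{Lyapunov functions}

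\begin{Def}
A $C^3$ function $F:[1,\infty)\to(0,\infty)$ is $K$-regular if $|F^{(i)}(E)|\le KE^{-i}F(E)$ for $i=1,2,3$.
We write $|\Psi|_F^2=\sum_EF(E)|\Psi(E)|^2$, and $|\Psi|_m^2$ when $F(E)=E^m$.
\end{Def}

\begin{Prop}\label{Plyapunov}
Let $F$ be $K$-regular, let $\Psi$ be a fixed vector supported in $E\ge E_*$, and let $\EE_j$ be the average over $\phi_j$.
\begin{enumerate}
\item If $\eta=0$, then with $\mathcal L$ as in \eqref{generator},
$$\EE_j|\mathcal T_j\Psi|_F^2\le\sum_E\big(F+\mathcal LF+C_KE^{-7/2}F\big)(E)\,|\Psi(E)|^2 .$$
\item If $\eta\in[0,1]$, $\Psi=(a,0)$ and $E_*$ is large enough depending on $K$, then
$$\EE_j|\mathcal T_j^{++}a|_F^2\le\sum_E\Big(1-\frac\eta{2\sqrt E}+C_KE^{-3}\Big)F(E)\,|a_E|^2 .$$
\end{enumerate}
\end{Prop}

\begin{proof}
By \eqref{gauge}, the average cancels the interference between different initial channels:
$$\EE_j|\mathcal T_j\Psi|_F^2=\sum_{E,l}F(E+l\nu)\,\big|(\mathcal T_j)_{E+l\nu,E}\Psi(E)\big|^2,$$
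and likewise for $\mathcal T_j^{++}$.
Regularity gives $F(E')\le(1+|l|\nu)^KF(E)$ for $E'$ between $E$ and $E+l\nu$.

Let $\eta=0$. By \eqref{D2}, the sum over $l$ is
$$\Big(\sum_lq_l(E)F(E+l\nu)+O(E^{-4}F(E))\Big)|\Psi(E)|^2.$$
We expand $F(E+l\nu)$ to second order.
By \eqref{D1}, the Taylor remainders contribute $O(E^{-4}F)$.
Proposition \ref{Prates} then gives
$$\sum_lq_l(E)F(E+l\nu)=F+\mathcal LF+O(E^{-7/2}F).$$
This proves part 1.

The last expression is at most $(1+C_KE^{-3})F$.
For $\eta>0$, it follows from \eqref{D3} that
$$\sum_lF(E+l\nu)|S^{++}_{E+l\nu,E}|^2\le(1+C_KE^{-3}+C_K\eta E^{-1})F(E).$$
Passing from $S$ to $\mathcal T_j$ multiplies each term by $\e^{-2\im k_{E+l\nu}}\le1$.
For large $E$, we have $|S^{++}_{EE}|=1+O(E^{-1/2})$ and $2\im k_E=\eta E^{-1/2}(1+o(1))$.
So the term $l=0$ decreases by at least $\frac34\eta E^{-1/2}F(E)$, which proves part 2.
\end{proof}

\section{Absorbed solutions}\label{Ssolutions}

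\subsection{Gluing the columns}

We keep the setting of Section \ref{Scolumn}, with $\lambda=E_0\ge E_*$.
Let $\mathsf P=\one(E\ge E_*)$.
Starting from $\Psi_0=(\delta_{E_0},0)$, we use one of the two recursions
\begin{equation*}
\text{(A)}\quad\Psi_{j+1}=\mathsf P\,\mathcal T_j\Psi_j,\qquad\qquad
\text{(B)}\quad\Psi_{j+1}=(\mathsf P\,\mathcal T_j^{++}a_j,0),\ \text{ where }\Psi_j=(a_j,0).
\end{equation*}
We set $\Psi_j=0$ for $j<0$.
In both cases, $\Psi_j$ is independent of $\phi_j$ and supported in $E\geq E_*$, and $\mathsf P$ decreases every norm $|\cdot|_F$.
So Proposition \ref{Plyapunov} can be iterated.
By \eqref{D1}, we also have $|\mathcal T_j\Psi|_m\le C_m|\Psi|_m$ for every real $m$, so each $\Psi_j$ decays faster than any power of $E$.

Let $y^{(j)}$ be the solution of \eqref{ODE} on $(j-\delta_0,j+1+\delta_0)$ with amplitudes $\Psi_j$ at $x=j$. We define
$$
\hat Y(x)=\sum_{j\ge0}\big(\vartheta(x-j)-\vartheta(x-j-1)\big)\,y^{(j)}(x),
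$$
with $Y_E=0$ for $E\notin\mathcal E$.
Let $\|\cdot\|_{(j)}$ be the norm of $\mathcal H_\lambda$ restricted to $x\in[j,j+1]$.

\begin{Prop}\label{Pglue}
We have $(\hat H-i\eta)\hat Y=\hat f_{E_0,\eta}+\hat r$ pointwise, where for all $j$ and all $m\ge0$,
\begin{gather}
\|\hat Y\|_{(j)}^2\le C\sum_{|i-j|\le1}|\Psi_i|^2_{-1/2},\qquad
\|\hat Y'\|_{(j)}^2\le C\sum_{|i-j|\le1}|\Psi_i|^2_{1/2},\label{Ybound}\\
\|\hat r\|_{(j)}^2\le C_mE_*^{m+1}\sum_{|i-j|\le1}|\Psi_i|^2_{-m}.\label{rbound}
\end{gather}
The constants do not depend on $E_*$. For the recursion (A), $\hat r=P_*\hat r$.
\end{Prop}

\begin{proof}
By \eqref{D1}, on $[j,j+1]$ we have
\begin{equation}\label{pointwise}
|Y_E|+E^{-1/2}|Y_E'|\le CE^{-1/4}\sum_{|i-j|\le1}\sum_l2^{-|l|}|\Psi_i(E+l\nu)| .
\end{equation}
This gives \eqref{Ybound}. The function $(\hat H-i\eta)\hat Y$ has three kinds of contributions.
\begin{enumerate}
\item The gap at $0$ gives $\hat f_{E_0,\eta}$.
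\item The truncation of the channels gives $\overline W\,Y_{\min\mathcal E}$, in the channel $\min\mathcal E-\nu$. It satisfies \eqref{rbound} by \eqref{pointwise}.
\item The gap at $j\ge1$ gives $-2\vartheta'(\cdot-j)z'-\vartheta''(\cdot-j)z$, where $z=y^{(j)}-y^{(j-1)}$.
\end{enumerate}
In the last case, $z$ is a free solution with amplitudes $\Delta_j=\Psi_j-\mathcal T_{j-1}\Psi_{j-1}$.
This contribution therefore has norm at most $C|\Delta_j|_{1/2}$, and it lies in the same channels as $\Delta_j$.
The part of $\Delta_j$ in the channels $E<E_*$ has squared norm $|\cdot|^2_{1/2}$ at most $E_*^{m+1}|\mathcal T_{j-1}\Psi_{j-1}|^2_{-m}$.
For (A) there is no other part.
For (B), the other part is the left-moving component $-\mathsf P\mathcal T_{j-1}^{-+}a_{j-1}$, whose norm $|\cdot|_{1/2}$ is at most $C_m|\Psi_{j-1}|_{-m}$ by \eqref{D2}.
\end{proof}

\subsection{Descent to the low channels}

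\begin{proof}[Proof of Proposition \ref{Pdescent}]
We use the recursion (A) at real energy, that is, with $\eta$ replaced by $0$ in the construction.
Thus $\hat H\hat Y=\hat f+\hat r$, with $\hat f=\hat f_{E_0,0}$.
From now on, $\eta=R^{-5/2}$ is the parameter in $G$.
We put $\ell=E_0^{3-\epsilon}$ and $L=R^3$, and we fix an integer $m\ge16/\epsilon$.

\emph{Step 1: three Lyapunov functions.}
Let
$$F_0=2-E^{-1/4},\qquad F_1=E,\qquad F_2=F_0\,h,\quad\text{where }h=(1+E^3/\ell)^{-m}.$$
They are $K$-regular for some $K$ that depends only on $m$. Direct computation gives
$$\mathcal LF_0=-\tfrac9{16}\kappa E^{-13/4},\qquad\mathcal LF_1=-\kappa E^{-2},\qquad\mathcal Lh\le9\kappa m(m+1)h/\ell .$$
Moreover
$$\mathcal LF_2=h\mathcal LF_0+F_0\mathcal Lh+2\kappa F_0'h'/E,$$
and the last term is negative.
We now fix $E_*$ so large that $2C_KE^{-7/2}\le\frac\kappa{16}E^{-13/4}$ for $E\ge E_*$.
The errors in part 1 of Proposition \ref{Plyapunov} are then absorbed by the negative terms $\mathcal LF_0$, $\mathcal LF_1$ and $h\mathcal LF_0$ respectively.
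From $F_0$ and $F_1$ we obtain
\begin{equation}\label{L01}
\sum_j\EE_\phi|\Psi_j|^2_{-13/4}\le C,\qquad\sup_j\EE_\phi|\Psi_j|_1^2\le E_0,\qquad\sum_j\EE_\phi|\Psi_j|^2_{-2}\le CE_0 .
\end{equation}
From $F_2$ we obtain, for $j\le3\ell$,
\begin{equation}\label{L2}
\EE_\phi|\Psi_j|^2_{-3m}\le2^m\,\EE_\phi|\Psi_j|^2_{F_2}\le2^m(1+C/\ell)^jF_2(E_0)\le CE_0^{-\epsilon m}.
\end{equation}
By \eqref{rbound}, these bounds imply
\begin{equation}\label{rest}
\EE_\phi\|\hat r\|^2\le C,\qquad\EE_\phi\|\one(x\le2\ell)\hat r\|^2\le C\ell E_0^{-\epsilon m}\le CE_0^{-13}.
\end{equation}

\emph{Step 2: a cutoff.}
Let $0\le\zeta\le1$ be smooth, equal to $1$ for $x\le L$ and to $0$ for $x\ge2L$, with $|\zeta'|+|\zeta''|\le C/L$.
Then $\hat Z=\zeta\hat Y$ belongs to the domain of $\hat H$, and
$$\hat H\hat Z=\hat f+\zeta\hat r+\hat s,\qquad\hat s=-2\zeta'\hat Y'-\zeta''\hat Y .$$
Separating the cases $E\geq R$ and $E\le R$, we see that
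$$E^{-1/2}\le R^{-3/2}E+R^{3/2}E^{-2},\qquad E^{1/2}\le R^{-1/2}E+R^{5/2}E^{-2}.$$
We sum over $j\le3L$ and use \eqref{Ybound} and \eqref{L01}.
This gives $\EE_\phi\|\hat Z\|^2\le CE_0R^{3/2}$ and $\EE_\phi\|\hat s\|^2\le CL^{-2}E_0R^{5/2}$. Hence
\begin{equation}\label{small}
\EE_\phi\big(\eta\|\hat Z\|^2+\eta^{-1}\|\hat s\|^2\big)\le CE_0/R .
\end{equation}

\emph{Step 3: the balance of fluxes.}
On the support of $\hat f$, the component of $\hat Z$ in the channel $E_0$ is $\vartheta k^{-1/2}\e^{ikx}$ with $k=\sqrt{E_0}$.
Integrating by parts over the gap, we find $\im\langle\hat f,\hat Z\rangle=1$.
Since $\im\langle\hat H\hat Z,\hat Z\rangle=0$, it follows that
\begin{equation}\label{flux1}
\im\langle\zeta\hat r,\hat Z\rangle\le-1+\|\hat s\|\,\|\hat Z\| .
\end{equation}
Now let $\hat d=\hat Z-G\hat f$.
It satisfies $(\hat H-i\eta)\hat d=\zeta\hat r+\hat s_1$, with $\hat s_1=\hat s-i\eta\hat Z$.
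Since $\im\langle(\hat H-i\eta)\hat d,\hat d\rangle=\eta\|\hat d\|^2$, we get
\begin{equation}\label{flux2}
\im\langle\zeta\hat r,\hat d\rangle\ge\eta\|\hat d\|^2-\|\hat s_1\|\,\|\hat d\|\ge-\frac{\|\hat s_1\|^2}{4\eta}.
\end{equation}
Subtracting \eqref{flux2} from \eqref{flux1}, we arrive at
$$
\im\langle\zeta\hat r,G\hat f\rangle\le-1+\eta\|\hat Z\|^2+\eta^{-1}\|\hat s\|^2 .
$$
So the inequality $|\langle\hat\rho,G\hat f\rangle|\ge1-\Xi$ holds with
$$
\hat\rho=\one(x\geq2\ell)\zeta\hat r,\qquad
\Xi=\eta\|\hat Z\|^2+\eta^{-1}\|\hat s\|^2+\|\one(x\le2\ell)\hat r\|\,\|G\hat f\| .
$$
We have $\|G\hat f\|\le CR^{5/2}E_0^{1/4}\le CE_0^{21/4}$.
By \eqref{rest}, the last term of $\Xi$ has mean at most $CE_0^{-5/4}\le CE_0/R$.
Together with \eqref{small} and the first bound in \eqref{rest}, this completes the proof.
\end{proof}

\subsection{No early descent}

\begin{proof}[Proof of Proposition \ref{Pearly}]
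We use the recursion (B), with the given $\eta$ and with
$$E_*=E_0^\theta,\qquad\theta=\frac{2/5+\epsilon/2}{2/5+\epsilon}<1 .$$
Then $E_*\ge\eta^{-2/5-\epsilon/2}$.
For fixed $K$ and small $\eta$, we thus have $C_KE^{-3}\le\eta/(4\sqrt E)$ for all $E\ge E_*$.
Part 2 of Proposition \ref{Plyapunov}, with $F=E^{-m}$ and a fixed $m\geq0$, gives
$$
\frac\eta4\sum_j\EE_\phi|\Psi_j|^2_{-m-1/2}\le E_0^{-m}.
$$
Taking $m=0$ and using \eqref{Ybound}, we see that $\hat Y\in\mathcal H_\lambda$ almost surely.
For general $m$, \eqref{rbound} gives
$$\EE_\phi\|\hat r\|^2\le C_m\eta^{-1}E_*^{m+2}E_0^{-m}.$$
Hence $\hat Y$ is almost surely in the domain of $\hat H$, and $G\hat f_{E_0,\eta}=\hat Y-G\hat r$.
The channel $E'$ lies below $E_*/2$, so $Y_{E'}=0$.
Using $\eta^{-1}\le E_0^{5/2}$, we conclude that
$$
\EE_\phi\|G_{E',E_0}f_{E_0,\eta}\|^2\le\eta^{-2}\,\EE_\phi\|\hat r\|^2\le C_mE_0^{10-(1-\theta)m}.
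$$
It remains to choose $m$ large.
\end{proof}

\section{Proof of the corollary}\label{Scor}

The lower bounds are immediate from \eqref{lower}.
For the upper bounds, let $\psi(t)=U(t,0)\gamma_y$.
It stays in the Schwartz class, since the potential is smooth with bounded derivatives.
We write $\langle x\rangle=(1+x^2)^{1/2}$, and similarly for $p$.

We begin with the momentum.
Commuting $\partial_x^n$ with the potential gives $\frac d{dt}\|\partial_x^n\psi\|\le C_n\|\psi\|_{H^{n-1}}$.
By induction, $\|\psi(t)\|_{H^n}\le C_n(1+t)^n$, so $\av{|p|^{2q}}_T$ grows at most polynomially.
By the Cauchy--Schwarz inequality,
$$
\av{|p|^q}_T\le T^{q(1/5+\epsilon/2)}+\av{|p|^{2q}}_T^{1/2}\av{\one(p^2\ge T^{2/5+\epsilon})}_T^{1/2}.
$$
The last term is negligible by \eqref{upper}. Since $\epsilon$ is arbitrary, this proves the bound on $\av{|p|^q}_T$.

For the position, Jensen's inequality reduces the claim to $q=2n$, with $n\ge2$ an integer.
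Let $X(t)=\|\langle x\rangle^n\psi(t)\|$ and $P(t)=\|\langle p\rangle^n\psi(t)\|$.
We use the interpolation inequality of \cite{NP}: for $a,b>0$ and $0<\theta<1$,
$$
\|\langle p\rangle^{\theta a}\langle x\rangle^{(1-\theta)b}\psi\|\le C\|\langle x\rangle^b\psi\|^{1-\theta}\|\langle p\rangle^a\psi\|^\theta .
$$
With $a=b=n$ and $\theta=1/n$, it gives $\|\langle x\rangle^{n-1}\psi'\|\le CX^{1-1/n}P^{1/n}$. Therefore
$$
\frac d{dt}X^2\le4nX\|\langle x\rangle^{n-1}\psi'\|\le CX^{2-1/n}P^{1/n},
$$
that is, $\frac d{dt}X^{1/n}\le CP^{1/n}$.
Integrating and applying H\"older's inequality, we get
$$X(t)^2\le C+Ct^{2n-1}\int_0^tP(s)^2ds.$$
Averaging in time and over the randomness,
$$
\av{|x|^{2n}}_T\le C+CT^{2n}\av{\langle p\rangle^{2n}}_{2T}\le CT^{12n/5+\epsilon}.
$$
Again $\epsilon$ is arbitrary, and Corollary \ref{Cmoments} follows. \qed

\end{document}
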